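# The sharp modulus of continuity of the Dirichlet spectrum in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal Hölder modulus of continuity of the Dirichlet eigenvalues and resolvent over all bounded simply connected planar domains. The exponent 1/2 of Pang and Davies is replaced by the root $\gamma$ of $\gamma+B_b(-\gamma)=1$, where $B_b$ is the universal integral means spectrum. It satisfies $0.828<\gamma<1$. The estimate holds at the critical exponent with an absolute constant, and a single domain saturates it at all small scales. For an individual rough domain in any dimension, we show that the rate is governed by the correlation dimension of harmonic measure.

## 1. Introduction

How far can the Dirichlet eigenvalues move when the boundary moves by $t$? Bisterzo and Siclari [BS] express the leading term of an eigenvalue variation through an auxiliary minimization problem, and [BORS] extends this to multiple eigenvalues. For Dirichlet perturbations the minimum is a weighted capacity of the removed set. Its size must then be found separately. We find it when the whole boundary moves and may be fractal.

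For a bounded open set $U\subset\mathbb R^n$, write
$$\delta=\delta_U=\operatorname{dist}(\cdot,U^c),\qquad U_t=\{\delta>t\}.$$
Let $\lambda_k(U)$ be the Dirichlet eigenvalues. We regard $R_U=(-\Delta_U)^{-1}$ and $T_U=(1-\Delta_U)^{-1}$ as operators on $L^2(\mathbb R^n)$, extending functions by zero.

Let $\mathcal O$ be the class of nonempty bounded open planar sets with connected complement, that is, with all components simply connected. Let $d(U,V)$ be the Hausdorff distance between $U^c$ and $V^c$.

### Previous results

- Šverák [Šv] proved that the Dirichlet problem is continuous on $\mathcal O$ with respect to $d$, without a rate. For uniformly Lipschitz domains the rate is linear [SS].
- For simply connected planar $\Omega$, Pang [Pa] proved $\lambda_1(\Omega_t)-\lambda_1(\Omega)=O(t^{1/2})$.
- Davies [D1, D2] proved $\lambda_k(\Omega_t)-\lambda_k(\Omega)=O(t^{2/c})$ for all $k$ when Hardy's inequality holds with constant $c^2$. For simply connected planar domains this again gives $t^{1/2}$, the best spectral exponent we know of in this class. It is used, for example, in [BB].
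- Rohde and Zinsmeister [RZ] studied the analogous question for the conformal radius. They placed its critical exponent between 0.59 and 0.91, and showed that Kraetzer's conjecture on integral means would give $2\sqrt2-2$. The exponent $\gamma$ below is their exponent.

### New results

For $g$ univalent in the unit disc $\mathbb D$, put
$$\beta_g(s)=\limsup_{r\to1}\frac{\log\int_0^{2\pi}|g'(re^{i\theta})|^s\,d\theta}{\log\frac1{1-r}},\qquad B_b(s)=\sup_{g\text{ bounded}}\beta_g(s).$$
For $s>0$, the function $B_b(-s)$ is nonnegative, and it is nondecreasing by Hölder's inequality. Hence
$$\gamma+B_b(-\gamma)=1$$
has at most one positive root. Section 6 shows that the root exists and that $\gamma<1$.

**Theorem 1.**

(a) *There is an absolute constant $C$ such that, for all $U,V\in\mathcal O$ and all $k\ge1$,*
$$\|T_U-T_V\|\le C\,d(U,V)^\gamma,\qquad
\frac{|\lambda_k(U)-\lambda_k(V)|}{\lambda_k(U)+\lambda_k(V)}\le C\Big(d(U,V)\sqrt{\lambda_k(U)}\Big)^{\gamma}.$$

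(b) *There is a bounded simply connected domain $\Omega^*$ such that*
$$\lambda_1(\Omega^*_t)-\lambda_1(\Omega^*)\asymp t^\gamma\quad\text{for all small }t>0.$$

Part (a) is therefore sharp for every $k$, up to an absolute constant: take for $U$ the union of $k$ disjoint translates of $\Omega^*$, and $V=U_t$.

Binder, Ivrii, Prause and Smirnov [BIPS], building on [OA], recently proved $B_b(s)\le s^2/4$ for $|s|\le2$. This gives
$$\gamma\ge2\sqrt2-2=0.828\ldots$$
The published bound $B_b(-1)\le0.403$ of [HS], with $B_b(-\gamma)\le\gamma B_b(-1)$, already gives $\gamma>0.71$. Our proofs use neither bound.

The second theorem treats individual domains. A domain $\Omega\subset\mathbb R^n$ satisfies the *capacity density condition* (CDC) if
$$\operatorname{cap}\big(\overline B(\xi,r)\setminus\Omega,\,B(\xi,2r)\big)\ge c\,r^{n-2}\qquad(\xi\in\partial\Omega,\ r>0).$$
Every bounded simply connected planar domain satisfies it. For univalent $g$, put
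$$\rho_g(z)=(1-|z|^2)|g'(z)|,\qquad A_g(t)=\operatorname{Area}\{z\in\mathbb D:\rho_g(z)<t\}.$$

**Theorem 2.** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded CDC domain. Let $\omega$ be its harmonic measure from a point $p$, and put*
$$W(t)=t^{2-n}\,(\omega\otimes\omega)\{(\xi,\zeta):|\xi-\zeta|<t\}.$$
*For every $k\geq1$ and $\eta>0$ there are $c,C>0$ such that, for small $t$,*
$$\lambda_1(\Omega_t)-\lambda_1(\Omega)\ge cW(t),\qquad \lambda_k(\Omega_t)-\lambda_k(\Omega)\le Ct^{-\eta}W(t).$$
*If $n=2$ one can take $\eta=0$. In particular, if $g:\mathbb D\to\Omega$ is conformal with $g(0)=p$, then*
$$\lambda_1(\Omega_t)-\lambda_1(\Omega)\asymp W(t)\asymp A_g(t).$$

Thus, in every dimension, the lower and upper convergence exponents of $\lambda_1$ equal the lower and upper correlation dimensions of $\omega$, minus $n-2$.

We also obtain the optimal Sobolev regularity of the Dirichlet problem in $\mathcal O$. For Lipschitz domains the corresponding threshold is $3/2$ [JK].

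**Corollary 3.** *If $U\in\mathcal O$, $f\in L^2(\mathbb R^2)$ and $u=T_Uf$, then*
$$\|u(\cdot-h)-u\|_{H^1(\mathbb R^2)}\le C|h|^{\gamma/2}\|f\|_{L^2}\qquad(|h|\le1),$$
*with $C$ absolute. Hence $u\in H^s(\mathbb R^2)$ for all $s<1+\gamma/2$. On the other hand, there is $\psi\in C_c^\infty(\Omega^*)$ with $R_{\Omega^*}\psi\notin H^{1+\gamma/2}(\mathbb R^2)$.*

To our knowledge, the endpoint estimate and the extremal domain are new even for the conformal radius. We do not determine the numerical value of $\gamma$.

### Method

We reduce everything to one boundary-layer integral of the Green function, and study its supremum $N(t)$ over simply connected domains. Grafting small copies of one near-extremal domain onto another gives $N(rt)\ge cN(r)N(t)$. Localizing the resolvent gives the reverse inequality. Together these force a pure power law.

The grafting is in the spirit of the fractal approximation of Carleson–Jones [CJ] and Makarov [Ma]. Here Hardy's inequality shows that the grafts screen each other by only a constant factor. Sums of squares of harmonic measure have also appeared in work on the flux through rough Robin boundaries [HL, DD].

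## 2. The boundary layer

We write $\|\cdot\|$ for the $L^2$ norm and the $L^2$ operator norm. Integrals over sets such as $\{\delta<t\}$ are taken inside the open set under discussion. Green functions are the kernels of $R_U$, extended by zero.

Besides textbook elliptic theory, we use the following results.

**(A) Ancona [An].** A bounded CDC domain $\Omega$ is regular for the Dirichlet problem. It satisfies $\omega^y(B(\xi,2r))\ge c$ for $\xi\in\partial\Omega$ and $y\in\Omega\cap B(\xi,r)$. It also satisfies Hardy's inequality
$$\|v/\delta\|^2\le K\|\nabla v\|^2\qquad(v\in H^1_0(\Omega)).$$
Every $U\in\mathcal O$ satisfies Hardy's inequality with $K=16$. By duality, Hardy's inequality on $U$ gives
$$\|\nabla R_Uf\|\le\sqrt K\,\|\delta f\|.\tag{1}$$

**(B) Cranston–McConnell [CM].** If $Y\subset\mathbb R^2$ is bounded and open and $w>0$ is harmonic in $Y$, then $R_Yw\le C|Y|\,w$ in $Y$, with $C$ absolute.

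**(C) Koebe [Po].** If $g$ is univalent in $\mathbb D$, then
$$\tfrac14\rho_g\le\delta_{g(\mathbb D)}\circ g\le\rho_g,\qquad \rho_g(z)\ge|g'(0)|\Big(\frac{1-|z|}{1+|z|}\Big)^2,\qquad |g(z)-g(0)|\ge\tfrac14|g'(0)||z|.$$

### The capacity of the layer

Let $D_t=R_U-R_{U_t}$ and $u=R_Uf$. The function $R_{U_t}f$ is the projection of $u$ onto $H^1_0(U_t)$ in the Dirichlet inner product. Therefore
$$\langle D_tf,f\rangle=\|\nabla D_tf\|^2=\mathcal C(u,t):=\min\{\|\nabla v\|^2:\ u-v\in H^1_0(U_t)\}.\tag{2}$$
This is the weighted capacity appearing in [BS].

Let $\chi_t=\min\{1,(2-\delta/t)_+\}$. Then $(1-\chi_t)u\in H^1_0(U_t)$. Testing the equation for $u$ with $\chi_t^2u$ gives
$$\mathcal C(u,t)\le\|\nabla(\chi_tu)\|^2=\int|\nabla\chi_t|^2u^2+\int\chi_t^2uf.\tag{3}$$

The kernel $D_t(x,y)=G_U(x,y)-G_{U_t}(x,y)$ is nonnegative, and it is harmonic in each variable on $U_t\times U_t$. Let $\psi_x$ be a smooth radial probability density supported in $B(x,\delta(x)/4)$. The mean value property gives
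$$D_t(x,y)=\langle D_t\psi_x,\psi_y\rangle\qquad\text{if }\delta(x),\delta(y)\ge4t.\tag{4}$$

For a bounded domain $\Omega$ and $p\in\Omega$, put $G=G_\Omega(\cdot,p)$, $G_t=G_{\Omega_t}(\cdot,p)$ and $\Sigma_t=\{t\le\delta<2t\}$. Define
$$H(t)=H_{\Omega,p}(t)=\int_{\{\delta<t\}}\frac{G^2}{\delta^2},\qquad S(t)=t^{-2}\int_{\Sigma_t}G^2.$$

**Lemma 4.** *Suppose that $\Omega$ satisfies Hardy's inequality and $0<t\le\delta(p)/4$. With positive constants depending only on $n$ and $K$:*

1. $H(t)\asymp H(2t)\asymp S(t)\asymp D_t(p,p)$;
2. $\|(G-G_t)/\delta\|^2\le CH(t)$;
3. $H(\eta t)\le C\eta^aH(t)$ *for* $0<\eta\le1$.

*Proof.* By the mean value property, $u=R_\Omega\psi_p$ equals $G$ on $\{\delta\le2t\}$, and $D_t\psi_p=G-G_t$. The latter function equals $G$ on $\{\delta\le t\}$. Also $\chi_t\psi_p=0$. So Hardy's inequality and (2)–(4) give
$$H(t)\le\|(G-G_t)/\delta\|^2\le KD_t(p,p)\le KS(t)\le4K\big(H(2t)-H(t)\big).\tag{5}$$
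In particular $H(t)\le\frac{4K}{4K+1}H(2t)$. Iterating this proves part 3.

Since $H(2t)\le H(t)+S(t)$, parts 1 and 2 follow from (5) once we show $S(t)\le CH(t)$.

Let $x\in\Sigma_t$ and let $\xi$ be a nearest boundary point. The ball $B(x,\delta(x))$ does not contain $p$, because $\delta<4t$ on it. Let $B'$ be the ball of radius $t/4$ centred at the point of $[x,\xi]$ at distance $t/2$ from $\xi$. Then $B'\subset B(x,\frac78\delta(x))$, and $\delta<t$ on $B'$. Harnack's inequality gives
$$G(x)^2\le Ct^{-n}\int_{B(x,2t)\cap\{\delta<t\}}G^2.$$
Integrating over $x\in\Sigma_t$ yields $S(t)\le Ct^{-2}\int_{\{\delta<t\}}G^2\le CH(t)$. ∎

**Lemma 5.** *Let $0<t\le\delta(p)/9$.*

1. *If $\Omega$ is a bounded CDC domain, then $H(t)\asymp W(t)$.*
2. *If $g:\mathbb D\to\Omega$ is conformal and bounded with $g(0)=p$, then $H(t)\asymp A_g(t)$, with absolute constants.*

*Proof of 1.* Put $J(t)=t^{2-2n}\int_{\mathbb R^n}\omega(B(x,t))^2\,dx$. By Fubini's theorem,
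$$cW(t)\le J(t)\le CW(2t).$$

We have $\Delta G=\omega$ in $\mathbb R^n\setminus\{p\}$ in the sense of distributions. If $B(x,t)$ meets $\partial\Omega$, then $\delta<3t$ on $B(x,2t)$, and testing with a cutoff gives
$$\omega(B(x,t))\le Ct^{-2}\int_{B(x,2t)}G.$$
Square this, apply Cauchy–Schwarz, and integrate in $x$. We get
$$cW(t)\le J(t)\le Ct^{-2}\int_{\{\delta<3t\}}G^2\le CH(3t)\le CH(t).$$

For the converse, let $x\in\Sigma_t$ and $|y-x|=t/2$. Let $f_1,f_2$ be the uniform probability densities on $B(x,t/4)$ and $B(y,t/4)$. By the mean value property and (1),
$$G_\Omega(x,y)=\langle R_\Omega f_1,f_2\rangle\le K\|\delta f_1\|\|\delta f_2\|\le Ct^{2-n}.$$
By (A), $\omega^y(B(x,8t))\ge c$ for these $y$. The maximum principle in $\Omega\setminus\overline B(x,t/2)$, evaluated at $p$, gives
$$G(x)\le Ct^{2-n}\omega(B(x,8t)).$$
Hence $S(t)\le CJ(8t)\le CW(16t)$. Replacing $t$ by $t/16$ and using Lemma 4 gives $H(t)\le CW(t)$.

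*Proof of 2.* Changing variables,
$$H(t)=\frac1{4\pi^2}\int_{\{\delta\circ g<t\}}\log^2\frac1{|z|}\;\frac{|g'(z)|^2}{\delta(g(z))^2}\,dA(z).\tag{6}$$
By (C), the integrand is comparable to 1 for $|z|>1/2$. Also by (C),
$$\{\delta\circ g<t/4\}\subset\{\rho_g<t\}\subset\{\delta\circ g<t\}\cap\{|z|>1/2\}.$$
Thus $cH(t/4)\le A_g(t)\le CH(t)$, and Lemma 4 completes the proof. ∎

## 3. Proof of Theorem 2

In this section constants may depend on $\Omega$, $p$ and the eigenfunctions involved.

**Lemma 6.** *Let $\phi$ be a Dirichlet eigenfunction of $\Omega$ and let $0<\theta\le1/2$. Then $|\phi|\le C_\theta G^{1-\theta}$ near $\partial\Omega$. If $n=2$, this also holds with $\theta=0$.*

*Proof.* Let $\lambda$ be the eigenvalue and let $Y=\{x\in\Omega:\delta(x)<s\}$, where $s\le\delta(p)/2$. As $s\to0$ we have $|Y|\to0$. Hence $\Lambda=\lambda_1(Y)\to\infty$ by the Faber–Krahn inequality. Take $s$ so small that $\Lambda>\lambda$.

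Choose $C_0$ with $|\phi|\le C_0G$ on $\{\delta\ge s/2\}$. Then $(\pm\phi-C_0G)_+\in H^1_0(Y)$. The functions $\pm(\phi-\lambda R_Y\phi)-C_0G$ are harmonic in $Y$, and their positive parts also lie in $H^1_0(Y)$. The weak maximum principle gives
$$|\phi|\le C_0G+\lambda R_Y|\phi|\quad\text{in }Y.$$
Since $R_Y$ preserves positivity and $\|\lambda R_Y\|<1$, iteration gives
$$|\phi|\le C_0\sum_{m\ge0}(\lambda R_Y)^mG=C_0\Big(G+\lambda\int_0^\infty e^{\lambda\tau}P_\tau G\,d\tau\Big),$$
where $P_\tau$ is the Dirichlet heat semigroup of $Y$.

If $n=2$ and $s$ is small, (B) gives $\lambda R_YG\le G/2$. The series is then at most $2G$.

In any dimension, $P_\tau G\le G$ because $G$ is positive and harmonic in $Y$. Also $P_\tau G\le Ce^{-\Lambda\tau}$, because $G$ is bounded on $Y$ and $P_1$ maps $L^2$ boundedly to $L^\infty$. Hence $P_\tau G\le CG^{1-\theta}e^{-\theta\Lambda\tau}$. It suffices to choose $s$ with $\theta\Lambda>\lambda$. ∎

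Since the sets $\Omega_t$ exhaust $\Omega$, we have $\lambda_k(\Omega_t)\to\lambda_k(\Omega)$. So it is enough to estimate differences of reciprocals.

**Upper bound.** Let $\phi_1,\dots,\phi_k$ be the first $k$ orthonormal eigenfunctions of $\Omega$. Use their span in the max–min principle for $R_{\Omega_t}=R_\Omega-D_t$. With (2) and (3), this gives
$$\frac1{\lambda_k(\Omega)}-\frac1{\lambda_k(\Omega_t)}\le\sum_{j\le k}\langle D_t\phi_j,\phi_j\rangle\le Ct^{-2}\sum_{j\le k}\int_{\{\delta<2t\}}\phi_j^2.$$
If $n=2$, Lemmas 4–6 bound the right side by $CH(2t)\le CW(t)$.

In general, separating the cases $G\ge t^4$ and $G<t^4$ gives $G^{2-2\theta}\le t^{-8\theta}G^2+t^4$. The right side is therefore at most $C(t^{-8\theta}W(t)+t^2)$. Finally $W(t)\ge ct^2$ by Cauchy–Schwarz, since $\partial\Omega$ can be partitioned into $O(t^{-n})$ sets of diameter less than $t$. Take $8\theta\le\eta$.

**Lower bound.** Take $\phi_1>0$, and let $\varphi_t\ge0$ be a normalized first eigenfunction of $\Omega_t$. Since $\lambda_1(\Omega)$ is simple and $\lambda_1(\Omega_t)\to\lambda_1(\Omega)$, we have $\varphi_t\to\phi_1$ in $L^2$.

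Let $B=B(p,\delta(p)/4)$. Harnack's inequality in each variable gives $D_t(x,y)\ge cD_t(p,p)$ on $B\times B$. The kernel is nonnegative everywhere, so
$$\frac1{\lambda_1(\Omega)}-\frac1{\lambda_1(\Omega_t)}
=\frac{\langle D_t\phi_1,\varphi_t\rangle}{\langle\phi_1,\varphi_t\rangle}
\ge cD_t(p,p)\int_B\phi_1\int_B\varphi_t\ge cW(t)$$
for small $t$, by Lemmas 4 and 5. The last assertion of the theorem follows from Lemma 5. ∎

## 4. Grafting

From now on $n=2$. In Sections 4 and 5 all constants are absolute. Define
$$N(t)=\sup_{\Omega,\,p}H_{\Omega,p}\big(t\,\delta_\Omega(p)\big)\qquad(0<t\le1),$$
where the supremum is over bounded simply connected $\Omega$ and $p\in\Omega$. By similarity invariance we may take $p=0$ and $\delta(0)=1$.

The function $N$ is nondecreasing, and it is bounded by (6) and (C). The unit disc and Lemma 4 give, respectively,
$$N(t)\ge ct,\qquad N(t)\le CN(t/2).\tag{7}$$

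**Proposition 7.** *Let $\Omega$ be bounded and simply connected with $\delta_\Omega(0)=1$, and let $0<r,t\le1/10$. There is a simply connected domain $\Omega'$ with $B(0,1/2)\subset\Omega'\subset\Omega$ and*
$$H_{\Omega',0}(rt)\ge c\,H_{\Omega,0}(r)\,N(t).$$

*Proof.* **Step 1: the graft.** By Lemma 5 there is a univalent $g$ with $g(0)=0$, $g'(0)\ge1$ and $A_g(t)\ge cN(t)$. Dividing by $g'(0)$ can only increase $A_g(t)$, so assume $g'(0)=1$.

By (C), $\{\rho_g<t\}\subset\{|z|>1/2\}$. After replacing $g(z)$ by a suitable rotation $e^{-i\alpha}g(e^{i\alpha}z)$, the set
$$E=\{z\in\mathbb D:\rho_g(z)<t,\ |\arg z|\le\pi/4\}$$
has area $|E|\ge cN(t)$.

Let $F=1/g$ and $L=\widehat{\mathbb C}\setminus F(\mathbb D)$. By (C), $L$ is a continuum in $\overline B(0,4)$, and $|F(z)|\le4/|z|$. The function $F(z)-1/z$ is holomorphic in $\mathbb D$, so the maximum principle gives
$$|F(z)-1/z|\le5.\tag{8}$$
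Attach a stem to $L$ by setting
$$\Gamma=L\ \cup\ F\big((-1,-\tfrac1{20}]\big)\ \cup\ \big[F(-\tfrac1{20}),-20\big].$$
As $z\to-1$, $F(z)$ accumulates only on $L$. Hence $\Gamma$ is a continuum. By (8),
$$-20\in\Gamma\subset\overline B(0,25)\cap\{\operatorname{Re}w\le4\}.\tag{9}$$

Let $P=\{z:\frac1{40}<|z|<1,\ \operatorname{Re}z>0\}$. Then
$$F(P)\subset B(0,45)\cap\{\operatorname{Re}w>-5\},\qquad F(P)\cap\Gamma=\emptyset.\tag{10}$$
The inclusion follows from (8). The disjointness follows from the injectivity of $F$, together with the fact that the straight segment in $\Gamma$ lies in $\{\operatorname{Re}w\le-15\}$.

**Step 2: the sites.** Here $G,H,S,\delta$ refer to $(\Omega,0)$. Put $\sigma=\eta r$, where $0<\eta\le1/200$, and let $G_*=G_{45\sigma}$. By Lemma 4,
$$r^{-2}\int_{\Sigma_r}(G-G_*)^2\le4\|(G-G_*)/\delta\|^2\le CH(45\eta r)\le C\eta^aS(r).$$
Fix an absolute $\eta$ for which $C\eta^a\le1/4$. The triangle inequality gives
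$$r^{-2}\int_{\Sigma_r}G_*^2\ge\tfrac14S(r)\ge cH(r).$$

Take a square grid of side $r$. In each square meeting $\Sigma_r$, choose a point of $\Sigma_r$ at which $G_*^2$ is at least half its supremum over that part of the square. Sort the squares into 121 classes by their coordinates modulo 11, and keep the class with the largest sum. Discard points where $G_*=0$. We obtain finitely many $x_j\in\Sigma_r$ with
$$|x_i-x_j|\ge10r\quad(i\ne j),\qquad G_*(x_j)>0,\qquad\sum_jG_*(x_j)^2\ge cH(r).\tag{11}$$

**Step 3: the new domain.** Let $\delta_j=\delta(x_j)$, and let $\xi_j\in\partial\Omega$ be a nearest point to $x_j$. Put
$$\Phi_j(w)=\xi_j+\sigma\,\frac{x_j-\xi_j}{\delta_j}\,(w+20),\qquad\Gamma_j=\Phi_j(\Gamma).$$
By (9), $\xi_j\in\Gamma_j\subset\overline B(\xi_j,45\sigma)$. So $\Omega\setminus\bigcup_j\Gamma_j$ has connected complement and contains $\Omega_{45\sigma}$.

Let $\Omega'$ be its component containing $0$. It is simply connected and contains $B(0,1/2)$. Its Green function $G'$ with pole $0$ satisfies $G'\ge G_*$.

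The discs $B_j=B(x_j,\delta_j)$ are pairwise disjoint and do not contain $0$. Moreover, $B_j$ does not meet $\Gamma_i$ for $i\ne j$. Thus $G'$, extended by zero, is nonnegative and harmonic in $B_j\setminus\Gamma_j$. This open set contains the following two sets.

- The disc $B(x_j,\delta_j-24\sigma)$, because that disc lies in $\Phi_j(\{\operatorname{Re}w>4\})$.
- The set $\Phi_j(F(P))$. It misses $\Gamma_j$ by (10). For $w\in F(P)$ we have
$$|w+20|^2<65^2<2\cdot200\cdot15\le2(\delta_j/\sigma)\operatorname{Re}(w+20),$$
which says that $\Phi_j(w)\in B_j$.

**Step 4: the estimate.** By (8), $|\Phi_j(F(\frac1{20}))-x_j|\le\delta_j-35\sigma$. Since $\delta_j/\sigma\le2/\eta$, Harnack's inequality in $B(x_j,\delta_j-24\sigma)$ gives
$$G'\big(\Phi_j(F(\tfrac1{20}))\big)\ge cG'(x_j)\ge cG_*(x_j).$$

The function $G'\circ\Phi_j\circ F$ is nonnegative and harmonic in the fixed domain $P$. Apply Harnack's inequality first in $P$, and then in the discs $B(\frac34e^{i\theta},\frac14)\subset P$ with $|\theta|\le\pi/4$. This gives
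$$G'\big(\Phi_j(F(z))\big)\ge cG_*(x_j)(1-|z|)\qquad(z\in E).\tag{12}$$
In particular, $y=\Phi_j(F(z))$ belongs to $\Omega'$ for $z\in E$.

The Schwarz–Pick lemma, applied to $F^{-1}$, gives $\operatorname{dist}(F(z),L)\le(1-|z|^2)|F'(z)|$. Since $|g|\ge1/8$ on $E$, we get
$$\delta_{\Omega'}(y)\le\sigma(1-|z|^2)|F'(z)|=\sigma\frac{\rho_g(z)}{|g(z)|^2}<64\sigma t<rt.\tag{13}$$

The Jacobian of $z\mapsto y$ is $\sigma^2|F'(z)|^2$. So (12) and the first inequality in (13) give
$$\int_{\Phi_j(F(E))}\frac{(G')^2}{\delta_{\Omega'}^2}\ge cG_*(x_j)^2|E|.$$
The sets $\Phi_j(F(E))$ are disjoint and lie in $\{\delta_{\Omega'}<rt\}$. Summing over $j$ and using (11) proves the proposition. ∎

Since $\delta_{\Omega'}(0)\ge1/2$, we have $H_{\Omega',0}(rt)\le N(2rt)$. Taking the supremum over $\Omega$ and using (7), we obtain
$$N(rt)\ge c\,N(r)N(t)\qquad(0<r,t\le1).\tag{14}$$
If $r$ or $t$ exceeds $1/10$, this follows directly from (7) and the boundedness of $N$.

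## 5. Localization

Define
$$M(t)=\sup\{\|R_U-R_{U_t}\|:\ U\in\mathcal O,\ U\subset\mathbb D\}\le1.$$

**Lemma 8.** *Let $U\in\mathcal O$, $u=R_Uf$, $r>0$ and $0<t\le1$. There is $v$ with $u-v\in H^1_0(U_{rt})$ and*
$$\|\nabla v\|^2+r^{-2}\|v\|^2\le CM(t)\int_{\{\delta<3r\}}\big(r^2f^2+|\nabla u|^2+r^{-2}u^2\big).$$

*Proof.* Take a smooth partition of unity $\{\zeta_j\}$ subordinate to discs $B_j$ of radius $r$ with bounded overlap, with $r|\nabla\zeta_j|+r^2|\Delta\zeta_j|\le C$.

If $B_j\subset U_r$ or $B_j\cap U=\emptyset$, put $v_j=0$.

Otherwise $\delta<3r$ on $B_j$. The set $U^j=U\cap B_j$ has connected complement $U^c\cup B_j^c$, so it belongs to $\mathcal O$. We have $\zeta_ju=R_{U^j}f_j$, where
$$f_j=\zeta_jf-2\nabla\zeta_j\cdot\nabla u-u\Delta\zeta_j\quad\text{on }U^j.$$
Put $v_j=(R_{U^j}-R_{(U^j)_{rt}})f_j\in H^1_0(B_j)$. By Poincaré's inequality, (2) and scaling,
$$r^{-2}\|v_j\|^2\le\|\nabla v_j\|^2\le r^2M(t)\|f_j\|^2.$$

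In all cases $\zeta_ju-v_j\in H^1_0(U_{rt})$, since $(U^j)_{rt}\subset U_{rt}$ and $U_r\subset U_{rt}$. Take $v=\sum_jv_j$ and use the bounded overlap. ∎

**Lemma 9.** *If $\Omega$ is bounded and simply connected, $0<r\le\delta(p)/12$ and $0<t\le1$, then*
$$H_{\Omega,p}(rt)\le CM(t)H_{\Omega,p}(r).$$

*Proof.* Let $u=R_\Omega\psi_p$. On $\{\delta<3r\}$ we have $\psi_p=0$ and $u=G$. Every competitor for $\mathcal C(u,3r)$ agrees with $u$ on this set. So (2), (4) and Lemma 4 give
$$\int_{\{\delta<3r\}}\big(|\nabla u|^2+r^{-2}u^2\big)\le\mathcal C(u,3r)+9H(3r)\le CH(r).$$
By Lemmas 4 and 8, $H(rt)\le C\,\mathcal C(u,rt)\le CM(t)H(r)$. ∎

The next proposition passes from a single pole to arbitrary $L^2$ data, losing only a constant.

**Proposition 10.** *$M(t)\le CN(t)$ for $0<t\le1$.*

*Proof.* Let $0<s\le1/2$ and $t\le s/4$. Let $U\in\mathcal O$ with $U\subset\mathbb D$, and let $f\in L^2(U)$ have norm 1. Write $f=f_1+f_2$, where $f_1=f\mathbf 1_{\{\delta<s\}}$.

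For $u=R_Uf_1$, inequality (1) gives $\|\nabla u\|\le4s$. Hardy's inequality then gives
$$s^{-2}\int_{\{\delta<3s\}}u^2\le9\|u/\delta\|^2\le Cs^2.$$
Lemma 8, applied with $s$ and $t/s$ in place of $r$ and $t$, yields
$$\langle D_tf_1,f_1\rangle\le Cs^2M(t/s).$$

If $\delta(x)\ge s$, apply Lemma 4 to the component of $U$ containing $x$. It gives
$$D_t(x,x)\le CN(t/\delta(x))\le CN(t/s).$$
By (4) and Cauchy–Schwarz, $D_t(x,y)\le CN(t/s)$ whenever $\delta(x),\delta(y)\ge s$. Since $\|f_2\|_{L^1}^2\le\pi$, we get
$$\langle D_tf_2,f_2\rangle\le CN(t/s).$$

As $D_t$ is a nonnegative operator, these two bounds give
$$M(t)\le Cs^2M(t/s)+CN(t/s).$$
By (14) and (7), $N(t/s)\le Cs^{-1}N(t)$. So $q=M/N$ satisfies
$$q(t)\le C_1s\,q(t/s)+C_1/s\qquad(t\le s/4),$$
with $C_1$ absolute. Fix $s$ with $C_1s\le1/2$.

The function $q$ is bounded on each interval $[t_0,1]$ with $t_0>0$. Its supremum $Q$ there satisfies
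$$Q\le\max\Big\{\sup_{[s/4,1]}q,\ \tfrac12Q+C_1/s\Big\}.$$
This bounds $Q$ independently of $t_0$. ∎

## 6. The critical exponent

**Proposition 11.** *The root $\gamma$ exists, $0<\gamma<1$, and $N(t)\asymp t^\gamma$ on $(0,1]$. There is a univalent map $g_*:\mathbb D\to\mathbb D$ with $A_{g_*}(t)\asymp t^\gamma$ for all small $t$.*

*Proof.* **A pure power law.** Lemma 9 and Proposition 10 give $N(rt)\le CN(r)N(t)$ for $r\le1/12$. For larger $r$ this follows from monotonicity and (7). Together with (14), it shows that $\ell(x)=-\log N(e^{-x})$ satisfies
$$|\ell(x+y)-\ell(x)-\ell(y)|\le C\qquad(x,y\ge0).$$
Hence $\lim_m2^{-m}\ell(2^mx)$ exists and differs from $\ell(x)$ by at most $C$. The limit is additive and nondecreasing, so it equals $\kappa x$ for some $\kappa\geq 0$. Thus
$$N(t)\asymp t^\kappa,\qquad M(t)\le Ct^\kappa.$$
Part 3 of Lemma 4 shows that $\kappa>0$. By Lemma 5, every bounded univalent $g$ satisfies
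$$A_g(t)\le C_g\,t^\kappa.\tag{15}$$

For $g(z)=z-z^2/2$, the set $\{\rho_g<t\}$ contains
$$\{re^{i\theta}:\sqrt t<\theta<1,\ 0<1-r<t/(4\theta)\}.$$
So $A_g(t)\ge ct\log(1/t)$, and (15) forces $\kappa<1$.

**An extremal map.** Apply Proposition 7 with $\Omega=\mathbb D$ and $r=1/10$. We get numbers $t_m\to0$ and simply connected domains $\Omega^m$ with
$$B(0,1/2)\subset\Omega^m\subset\mathbb D,\qquad H_{\Omega^m,0}(t_m)\ge ct_m^\kappa.$$
For $t_m\le r\le1/24$, Lemma 9 gives
$$ct_m^\kappa\le C(t_m/r)^\kappa H_{\Omega^m,0}(r).$$
So $H_{\Omega^m,0}(r)\ge cr^\kappa$ at every intermediate scale $r$.

Let $g_m:\mathbb D\to\Omega^m$ be conformal with $g_m(0)=0$. Then $|g_m'(0)|\ge1/2$, and Lemma 5 gives $A_{g_m}(r)\ge cr^\kappa$ for $t_m\le r\le1/24$. By the theorems of Montel and Hurwitz, a subsequence converges locally uniformly to a univalent $g_*:\mathbb D\to\mathbb D$. The reverse Fatou lemma gives
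$$A_{g_*}(2r)\ge\limsup_mA_{g_m}(r)\ge cr^\kappa\qquad(0<r\le1/24).\tag{16}$$

**Identification of $\kappa$.** For $s>0$,
$$\int_{\mathbb D}\rho_g^{-s}\,dA=s\int_0^\infty A_g(t)\,t^{-s-1}\,dt.\tag{17}$$
Let $g$ be bounded and univalent, and let $0<s<\kappa$. By (15), the integral (17) is finite. The means $m_s(r)=\int|g'(re^{i\theta})|^{-s}d\theta$ are nondecreasing in $r$, by subharmonicity. Integrating over $r<|z|<1$ therefore gives $m_s(r)(1-r)^{1-s}\le C$. Hence $\beta_g(-s)\le1-s$.

By (C), $|g'(z)|\ge c(1-|z|)$. It follows that
$$\beta_g(-\kappa)\le\beta_g(-s)+\kappa-s\le 1+\kappa-2s.$$
Letting $s\uparrow\kappa$ gives $B_b(-\kappa)\le1-\kappa$.

For $g=g_*$ and $s=\kappa$, the integral (17) diverges by (16). It would converge if $\beta_{g_*}(-\kappa)<1-\kappa$. Hence $B_b(-\kappa)=1-\kappa$, that is, $\kappa=\gamma$. ∎

*Remark.* The number $2\pi D_t(p,p)$ is the logarithm of the ratio of the conformal radii of $\Omega$ and $\Omega_t$ at $p$. So Lemma 4 and Proposition 11 show that the critical exponent in the problem of [RZ] is itself admissible, and that $g_*(\mathbb D)$ attains it at all small scales.

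## 7. Proofs of Theorem 1 and Corollary 3

**Theorem 1(b).** Take $\Omega^*=g_*(\mathbb D)$, and combine Theorem 2 with Proposition 11.

**Theorem 1(a).** Let $t=d(U,V)$. The resolvent bound is trivial unless $0<t\le1$. Put $X=U\cap V$. By the definition of $d$, the set $X$ contains both $U_t$ and $V_t$.

Let $u=T_Uf$. Then $\|u\|_{H^1}\le\|f\|$ and $u=R_U(f-u)$. The function $T_Xf$ is the $H^1$-orthogonal projection of $u$ onto $H^1_0(X)$, and this space contains $H^1_0(U_t)$. Lemma 8 with $r=1$, together with $M(t)\le Ct^\gamma$, gives
$$\langle(T_U-T_X)f,f\rangle=\|(T_U-T_X)f\|_{H^1}^2\le Ct^\gamma\|f\|^2.$$
The same holds with $V$ in place of $U$. Therefore
$$\|T_U-T_V\|\le Ct^\gamma,\qquad\|T_U-T_V\|_{L^2\to H^1}\le Ct^{\gamma/2}.\tag{18}$$

The eigenvalue inequality is invariant under dilations, so we may assume $\lambda_k(U)=1$. The min–max principle gives
$$\frac{|\lambda_k(V)-1|}{2(1+\lambda_k(V))}=\Big|\frac1{1+\lambda_k(U)}-\frac1{1+\lambda_k(V)}\Big|\le\|T_U-T_V\|\le C\,d(U,V)^\gamma.\qquad∎$$

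*Remark (domains with holes).* In Lemma 8, the hypothesis $U\in\mathcal O$ was used only to ensure $U\cap B_j\in\mathcal O$. This also holds if every component of $U^c$ has diameter at least $2r$. So (18) extends to all bounded open sets $U,V$ with this property, with a constant depending only on $r$. The number of holes is unrestricted.

**Corollary 3.** Write $f_h=f(\cdot-h)$. Then
$$u(\cdot-h)-u=(T_{U+h}-T_U)f_h+T_U(f_h-f).$$
Since $d(U+h,U)\le|h|$, the first term has $H^1$ norm at most $C|h|^{\gamma/2}\|f\|$ by (18). The second has $H^1$ norm at most $\|f_h-f\|_{H^{-1}(\mathbb R^2)}\le|h|\,\|f\|$. This proves the estimate. The Sobolev regularity follows from the characterization of $H^s$ by differences.

For sharpness, fix $p\in\Omega^*$ and let $u=R_{\Omega^*}\psi_p$. Then $\Delta u=\omega-\psi_p$ in $\mathbb R^2$. If $u\in H^{1+\gamma/2}(\mathbb R^2)$, then $\omega\in H^{-1+\gamma/2}(\mathbb R^2)$, and so
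$$\iint\frac{d\omega(\xi)\,d\omega(\zeta)}{|\xi-\zeta|^\gamma}=c\int_{\mathbb R^2}|\widehat\omega(y)|^2|y|^{\gamma-2}\,dy<\infty.$$
But the left side equals $\gamma\int_0^\infty W(t)\,t^{-\gamma-1}dt$. This diverges, because $W(t)\asymp t^\gamma$ for small $t$ by Theorem 1(b) and Theorem 2. ∎

## References

[An] A. Ancona, On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$, *J. London Math. Soc.* (2) 34 (1986).

[BB] L. Banjai, L. Boulton, Computation of sharp estimates of the Poincaré constant on planar domains with piecewise self-similar boundary, arXiv:1708.08401.

[BIPS] I. Binder, O. Ivrii, I. Prause, S. Smirnov, Brennan's conjecture and the universal integral means spectrum, arXiv:2610.23853.

[BORS] A. Bisterzo, R. Ognibene, P. Roychowdhury, G. Siclari, On the stability of eigenvalues of varying bilinear forms in abstract Hilbertian settings and applications, arXiv:2608.16788.

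[BS] A. Bisterzo, G. Siclari, Quantitative spectral stability for compact operators, arXiv preprint, July 2024.

[CJ] L. Carleson, P. W. Jones, On coefficient problems for univalent functions and conformal dimension, *Duke Math. J.* 66 (1992).

[CM] M. Cranston, T. R. McConnell, The lifetime of conditioned Brownian motion, *Z. Wahrsch. Verw. Gebiete* 65 (1983).

[D1] E. B. Davies, Sharp boundary estimates for elliptic operators, *Math. Proc. Cambridge Philos. Soc.* 129 (2000).

[D2] E. B. Davies, A review of Hardy inequalities, arXiv:math/9809159.

[DD] G. David, S. Decio, M. Engelstein, M. Filoche, S. Mayboroda, M. Michetti, Robin Green function estimates and a model of mammalian lungs, preprint, 2025.

[HL] T. C. Halsey, M. Leibig, The double layer impedance at a rough surface: theoretical results, *Ann. Physics* 219 (1992).

[HS] H. Hedenmalm, S. Shimorin, Weighted Bergman spaces and the integral means spectrum of conformal mappings, *Duke Math. J.* 127 (2005).

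[JK] D. Jerison, C. E. Kenig, The inhomogeneous Dirichlet problem in Lipschitz domains, *J. Funct. Anal.* 130 (1995).

[Ma] N. G. Makarov, Fine structure of harmonic measure, *St. Petersburg Math. J.* 10 (1999).

[OA] OpenAI, Brennan's conjecture and sharp inverse-square integral means; A strict inverse-first-power bound for univalent functions. Preprints, 2026.

[Pa] M. M. H. Pang, Approximation of ground state eigenvalues and eigenfunctions of Dirichlet Laplacians, *Bull. London Math. Soc.* 29 (1997).

[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[RZ] S. Rohde, M. Zinsmeister, Variation of the conformal radius, *J. Anal. Math.* 92 (2004).

[SS] G. Savaré, G. Schimperna, Domain perturbations and estimates for the solutions of second order elliptic equations, *J. Math. Pures Appl.* 81 (2002).

[Šv] V. Šverák, On optimal shape design, *J. Math. Pures Appl.* 72 (1993).
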